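\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\disc}{disc}

\title{On the number of fundamental groups of Galois-conjugate plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The complements of the complex plane curves of degree $d$ are shown to have $2^{\Theta(d^2)}$ different fundamental groups, and this order of growth is reached inside a single Galois orbit. More precisely, there is $c>0$ such that, for every large $d$, some curve of degree $d$ over a number field has $2^{cd^2}$ conjugates with pairwise non-isomorphic groups.

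These curves have the same combinatorics and their groups have the same profinite completion. They are constructed by deforming Azumaya algebras on products of hyperelliptic curves.
\end{abstract}

\maketitle

\section*{Introduction}

This work measures how far the fundamental group of a plane curve complement is from being determined by the singularities of the curve, or even by its equation up to Galois conjugation. The tools are the monodromy of a vertical projection, torsion points of hyperelliptic Jacobians, and deformations of projective bundles.

By the \emph{group} of a reduced curve $\cC\subset\PP^2$ we mean $\pi_1(\PP^2\setminus\cC)$. Zariski~\cite{Zar} discovered that it depends on the position of the singular points. Curves with the same combinatorics (degrees of the components, topological types of the singularities, and distribution of the local branches among the components) and pairwise non-homeomorphic embeddings form a \emph{Zariski tuple}, see~\cite{ACT}. The tuple is \emph{arithmetic} if its members are Galois conjugate. In that case their groups have isomorphic profinite completions, so counting finite quotients cannot separate them.

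Non-homeomorphic conjugate varieties go back to Serre~\cite{Ser}. For plane curves, arithmetic pairs were found by Artal, Carmona and Cogolludo~\cite{ACC} and by Shimada~\cite{Shi}, and a pair with non-isomorphic groups by Artal, Cogolludo, Guerville-Ball\'e and Marco~\cite{ACGM}. For compact surfaces much more is known about the Galois action on fundamental groups~\cite{BCG,GJ}.

In the quantitative direction, Artal and Tokunaga~\cite{AT} gave arbitrarily large Zariski tuples, and L\"onne and Penegini~\cite{LP} gave large tuples of branch curves. Degtyarev~\cite{Deg} constructed exponentially many (in the degree) equisingular families with the same combinatorics, all with abelian group. To our knowledge, no tuples of more than exponential size appear in the literature, even if nothing is asked about their groups or their equations.

This paper determines the order of growth. Let $a(d)$ be the largest number of non-isomorphic groups in the Galois orbit of a curve of degree $d$ defined over $\overline{\QQ}$. Let $t(d)$ be the number of homeomorphism types of all pairs $(\PP^2,\cC)$ of degree $d$. We prove that, for some constants $c_1,c_2>0$ and all large $d$,
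\[
2^{c_1d^2}\leq a(d)\leq t(d)\leq 2^{c_2d^2}.
\]
The number of groups in degree $d$ and the maximal size of an arithmetic Zariski tuple both lie between $a(d)$ and $t(d)$.

The groups will not be computed. We attach to each conjugate curve a subgroup of the $4$-torsion of a fixed Jacobian, whose dimension is proportional to $d$. There are $2^{cd^2}$ such subgroups, and each abstract group is compatible with only $2^{O(d)}$ of them. Comparing conjugate curves through finite data attached to a vertical projection is a technique from~\cite{ACC}. To keep the degree linear in the dimension of the Jacobian, we use an effective form of the deformation method of de~Jong~\cite{dJ}.

The curves are built in Section~\ref{sec-construction}, whose main step is Proposition~\ref{prop-kill}. Section~\ref{sec-groups} studies the isomorphisms between their groups and gives the lower bound in Theorem~\ref{thm-lower}. Section~\ref{sec-strata} contains the upper bound and the passage to number fields, which complete the proof of Theorem~\ref{thm-main}. All constants implied by the symbol $O$ are absolute.

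\section{Construction of the curves}\label{sec-construction}

\subsection{A hyperelliptic curve and its Galois action}
\mbox{}

Fix a positive integer $n\equiv209\bmod 420$. Then $n(n-1)$ is prime to $3$, $5$ and $7$, and $g:=\frac{n-1}{2}$ is even and larger than $100$. Following Belyi~\cite{Bel}, consider
\[
\beta(x):=nx^{n-1}-(n-1)x^n,\qquad
\lambda(x):=\frac{\beta(x)^3\,(10-3\beta(x))^7}{7^7}.
\]
The polynomials $\beta(x)$ and $t^3(10-3t)^7/7^7$ have critical values $0,1$, and the second one fixes $0$ and $1$. Hence, if $S:=\lambda^{-1}(\{0,1\})$, the map $\lambda:\CC\setminus S\to\CC\setminus\{0,1\}$ is an unramified cover of degree $10n$. The projective monodromy of the Legendre family $w^2=y(y-1)(y-\lambda)$ identifies $\pi_1(\CC\setminus\{0,1\})$ with $\Gamma(2)/\pm1$. In this way
\[
\Phi:=\pi_1(\CC\setminus S)
\]
becomes a subgroup of index $60n$ of $\PSL_2(\ZZ)$.

The roots $a_1,\dots,a_n$ of
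\[
f(x):=10-3\beta(x)=3(n-1)x^n-3nx^{n-1}+10
\]
are distinct and belong to $S$. Let $R$ be the smooth projective curve $z^2=\prod(x-a_i)$. It has genus $g$ and is defined over $\QQ$. Thus $\Aut(\CC)$ acts on the symplectic module
\[
V:=H^1(R;\ZZ/4)=H^1_{\text{\'et}}(R;\ZZ/4).
\]

\begin{lema}\label{lema-galois}
The image of $\Aut(\CC)$ contains the kernel of $\Sp(V)\to\Sp(V/2V)$.
\end{lema}

\begin{proof}
The reciprocal polynomial of $f$ is Eisenstein at $3$, so $f$ is irreducible. By its Newton polygon, $f$ has irreducible factors of degrees $1$ and $n-1$ over $\QQ_5$. Hence its Galois group is $2$-transitive.

One has $f'=3n(n-1)x^{n-2}(x-1)$, $f(0)=10$ and $f(1)=7$. Therefore the only multiple root of $f$ modulo $7$ is a double root at $1$, and the corresponding quadratic factor over $\QQ_7$ is Eisenstein in $x-1$. So, at each prime over $7$ of $k_0:=\QQ(\sqrt{-1},a_1,\dots,a_n)$, one of the differences $a_i-a_j$, $i<j$, has valuation $1$ and the others are units. By $2$-transitivity every pair occurs. Hence these $\binom n2$ differences are independent in $k_0^*/k_0^{*2}$.

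Let $J$ be the Jacobian of $R$. Over $k_0(J[4])$ the class of $(a_i,0)-\infty$ is divisible by $2$. The $2$-descent homomorphism defined by $x-a_j$, $j\neq i$, sends this class to $a_i-a_j$ modulo squares~\cite{Sch}. Thus all the differences become squares, and $[k_0(J[4]):k_0]\geq2^{\binom n2}$. On the other hand, $V\cong J[4]$ over $k_0$, and the Galois group of this extension embeds in the kernel of the statement. That kernel has order $2^{g(2g+1)}=2^{\binom n2}$.
\end{proof}

\begin{prop}\label{prop-orbit}
The orbit under $\Aut(\CC)$ of a free submodule $A\subset V$ of rank $g$ has at least $2^{g(g+1)/2}$ elements.
\end{prop}

\begin{proof}
The elements of the above kernel are the maps $1+2N$, where $b(u,v):=\langle Nu,v\rangle$ is any symmetric bilinear form on $\bar V:=V/2V$. Since $A$ is a direct summand, $1+2N$ preserves $A$ if and only if $N$ preserves its image $\bar A\subset\bar V$, that is, $b(\bar A,\bar A^\perp)=0$. The number of independent conditions on $b$ is the dimension of the image of $\bar A\otimes\bar A^\perp$ in $\operatorname{Sym}^2\bar V$. It equals $g^2-\binom i2$, where $i:=\dim(\bar A\cap\bar A^\perp)\leq g$.
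\end{proof}

\subsection{A relation among cup products}
\mbox{}

Consider two more smooth projective curves over $\QQ$,
\[
R':\ w^2=y^{g+1}+1,\qquad R_0:\ z^2=x^{2g+2}+1,
\]
of genera $g/2$ and $g$. The map $\pi(x,z)=(x^2,z)$ is a ramified double cover $R_0\to R'$. It is therefore surjective on $H_1$, and $\pi^*H^1(R';\ZZ/4)$ is free of rank~$g$.

Let $X_0:=R_0\times R'$. Subtract from the graph of $\pi$ two fibers $\{*\}\times R'$ and one fiber $R_0\times\{*\}$. This defines a line bundle $L$ whose class
\[
\omega_0\in H^1(R_0;\ZZ)\otimes H^1(R';\ZZ)
\]
corresponds, up to sign, to $\pi^*$ under Poincar\'e duality.

For a product of two hyperelliptic curves, $p$ will denote the natural map of degree $4$ onto $\PP^1\times\PP^1$, and $H:=p^*\cO(1,1)$. The same letter is used for the pull-back of $H$ to a blow-up. On $X_0$ one has $H\cdot H=8$, $L\cdot H=0$ and $L\cdot L=-2g$. Traceless endomorphisms are denoted by $\End_0$.

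\begin{lema}\label{lema-bundle}
Let $k:=40g$. There are a blow-up $\tilde X_0\to X_0$ at distinct points and a vector bundle $E$ of rank $4$ on $\tilde X_0$ such that:
\begin{enumerate}
\item $c_1(E)=\omega_0-2\sum e_i$, where the $e_i$ are the exceptional curves.
\item $H^2(\End_0E)=0$ and $H^2(\End E\otimes H^k)=0$.
\item Every space of sections of $\End E\otimes H^k$ of dimension at least $\chi(\End E\otimes H^k)$ generates this bundle at a general point.
\end{enumerate}
\end{lema}

\begin{proof}
Let $E_0:=\cO^{\oplus3}\oplus L$. The bundles $\End E_0$ and $\End_0E_0$ are sums of $16$ and $15$ line bundles $M$ with $M\cdot H=0$. Restricting repeatedly to a smooth curve in $|H|$, one gets
\begin{equation}\label{eq-h0}
h^0(M\otimes H^j)\leq\sum_{i=0}^j(8i+1)=(4j+1)(j+1)\qquad(j\geq0),
\end{equation}
and there are no sections for $j<0$. Since $H^g\otimes K_{X_0}^{-1}$ is effective, $h^0(\End_0E_0\otimes K_{X_0})$ is at most $15(4g+1)(g+1)$.

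A non-zero traceless matrix moves some hyperplane. Hence we can choose, one at a time, distinct points $P_1,\dots,P_r$ and hyperplanes $W_i\subset E_0|_{P_i}$, with
\[
r\leq15(4g+1)(g+1),
\]
such that no non-zero section of $\End_0E_0\otimes K_{X_0}$ preserves all the $W_i$. Near $P_i$ write $E_0=\ell_i\oplus\mathcal W_i$, where $\mathcal W_i$ has fiber $W_i$. Blow up the points, and let $E$ be the subsheaf of the pull-back of $E_0$ obtained by replacing $\ell_i$ with $\ell_i(-2e_i)$. It satisfies~(1).

A section of $\End_0E\otimes K_{\tilde X_0}$ gives, by Hartogs' Theorem, a section of $\End_0E_0\otimes K_{X_0}$. Since $K_{\tilde X_0}=K_{X_0}+\sum e_i$, its block in $\Hom(\mathcal W_i,\ell_i)\otimes K_{X_0}$ vanishes at $P_i$. So it preserves every $W_i$ and must be zero. Likewise, $\End E\otimes K_{\tilde X_0}\otimes H^{-k}$ has no sections because $k>g$. Serre duality gives~(2).

One has $\operatorname{ch}_2(\End E)=3(L\cdot L-4r)$. By Riemann--Roch, and since $g>100$,
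\begin{align*}
\chi(\End E\otimes H^k)&=16(2k+1-g)\left(2k+1-\tfrac g2\right)-6g-12r\\
&>99000\,g^2>15(4k+1)(k+1).
\end{align*}
Sections of $\End E\otimes H^k$ are also sections of $\End E_0\otimes H^k$. If a space of them has generic rank at most $15$, it injects into the sections of some $15$ of the $16$ summands. Then~\eqref{eq-h0} gives~(3).
\end{proof}

The class $\omega_0$ need not stay algebraic when $R_0$ moves, but the projective bundle $\PP(E)$ does deform. This is the mechanism of~\cite{dJ}, and Lemma~\ref{lema-bundle} adds to it a bound on degrees. Let $X:=R\times R'$.

\begin{prop}\label{prop-kill}
There exist a basis $\alpha_1,\dots,\alpha_g$ of a free submodule $A\subset V$, a basis $\eta_1,\dots,\eta_g$ of $H^1(R';\ZZ/4)$, and a curve $B\subset\PP^1\times\PP^1$ of bidegree $(O(g),O(g))$ such that
\[
\omega:=\sum_{j=1}^g\alpha_j\cup\eta_j\in H^2(X;\ZZ/4)
\]
vanishes on an unramified cover of degree $24$ of $X\setminus p^{-1}(B)$.
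\end{prop}

\begin{proof}
We proceed in four steps.

(P1) \emph{The family.} Binary forms of degree $2g+2$ without multiple roots form an irreducible smooth variety, which parametrizes double covers $R_t\to\PP^1$. Pass to a connected finite \'etale cover on which the local system $H^1(R_t;\ZZ/4)$ is trivial. Choose a smooth irreducible curve $T$ mapping to it, with points $t_0,t_1$ such that $R_{t_0}=R_0$ and $R_{t_1}=R$. Parallel transport of $\omega_0\bmod4$ gives classes $\omega_t$ on $X_t:=R_t\times R'$. The class $\omega:=\omega_{t_1}$ has the required form.

(P2) \emph{The deformation.} Over an \'etale neighborhood of $t_0$, extend the points $P_i$ to disjoint sections and blow them up, obtaining surfaces $\tilde X_t$. The obstructions to deforming the $\PGL_4$-torsor of $E$ along this family lie in $H^2(\End_0E)=0$. By Grothendieck's existence theorem and Artin approximation, $\End E$ extends to a family of Azumaya algebras $\cA_t$ over a smaller \'etale neighborhood $T'$, cf.~\cite{dJ}. The characteristic class of a $\PGL_4$-bundle in $H^2(-;\ZZ/4)$ is locally constant in families. So the class of $\cA_t$ equals $\omega_t$ away from the exceptional curves.

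The direct image of $\cA\otimes H^k$ on the smooth curve $T'$ is locally free, and its fiber at $t_0$ injects into $H^0(\End E\otimes H^k)$. By Lemma~\ref{lema-bundle}(2) and semicontinuity, its rank is at least $\chi(\End E\otimes H^k)$. By Lemma~\ref{lema-bundle}(3), it generates $\cA\otimes H^k$ at some point of $\tilde X_0$. This is an open condition. Hence, for all but finitely many $t\in T$, we have an algebra $\cA_t$ such that $\cA_t\otimes H^k$ is generated by its sections at a general point.

(P3) \emph{The cover.} For $4\times4$ matrices $u,v$ set
\[
Q(u,v):=\disc(u)\cdot\det\left(u^ivu^j\right)_{0\leq i,j\leq3},
\]
where the determinant is that of $16$ vectors in the space of matrices. This polynomial is invariant under conjugation and homogeneous of degree $76$. By Vandermonde's formula, $Q(u,v)\neq0$ exactly when $u$ has distinct eigenvalues and all the entries of $v$ in an eigenbasis of $u$ are non-zero.

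For $t$ as above, choose sections $u,v$ of $\cA_t\otimes H^k$ such that $Q(u,v)\in H^0(X_t,H^{76k})$ is not zero. Let $B_t$ be the divisor of its norm under $p$, plus the two rulings at infinity of $\PP^1\times\PP^1$. It has bidegree $(304k+1,304k+1)$.

We work outside $p^{-1}(B_t)$, where $H$ is trivial. The blown-up points can be ignored, since removing points from a complex surface changes neither $\pi_1$ nor $H^2$. The orderings of the eigenvalues of $u$ form an unramified cover of degree $24$. On it we have the spectral idempotents $\varepsilon_1,\dots,\varepsilon_4$ of $u$, and the sections $\varepsilon_iv\varepsilon_1$ are a frame of $\cA_t\varepsilon_1$. Thus $\cA_t=\End(\cA_t\varepsilon_1)$ becomes trivial, and $\omega_t$ vanishes on the cover.

(P4) \emph{The limit.} Take a sequence of such $t$ tending to $t_1$. The divisors $B_t$ lie in a fixed projective space, so we may assume that they converge to a divisor $B$. The variety $X\setminus p^{-1}(B)$ has a compact deformation retract. For $t$ in the sequence close to $t_1$, a differentiable trivialization of the family carries this retract into $X_t\setminus p^{-1}(B_t)$ and identifies $\omega$ with $\omega_t$. It is enough to pull back the cover of~(P3).
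\end{proof}

\subsection{The plane curves}\label{subsec-curves}
\mbox{}

In $\CC^2\subset\PP^1\times\PP^1$, with coordinates $(x,y)$, consider the reduced union of:
\begin{itemize}
\item[(C1)] the curve $y(y-1)(y-\lambda(x))=0$ and the vertical lines over $S$;
\item[(C2)] the horizontal lines $y^{g+1}+1=0$;
\item[(C3)] the affine part of $B$.
\end{itemize}
Its degree is at most $c_0g$ for an absolute constant $c_0$. Given a large integer $d$, take the largest admissible $g$ with $3c_0g\leq d$, so that
\begin{equation}\label{eq-g}
\frac{d}{3c_0}-210\leq g\leq\frac{d}{3c_0}.
\end{equation}
Add vertical lines until the degree is $d-1$. Let $\cC\subset\PP^2$ be the closure of the result together with the line at infinity. It has degree $d$, and more than half of its affine components are vertical lines. Note that (C1) and (C2) are defined over $\QQ$.

\section{Fundamental groups of the conjugate curves}\label{sec-groups}

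For $\sigma\in\Aut(\CC)$ write $U^\sigma:=\PP^2\setminus\cC^\sigma\subset\CC^2$ and $G^\sigma:=\pi_1(U^\sigma)$. By the Zariski--van Kampen Theorem, $G^\sigma$ is generated by at most $d$ elements.

\subsection{The vertical projection}
\mbox{}

The function $x$ is a submersion from $U^\sigma$ onto the complement of a finite set $S_\sigma\supset S$, with connected fibers. By~\cite[Lemma~1.5]{Nor} there is an exact sequence
\[
1\to K^\sigma\to G^\sigma\to\pi_1(\CC\setminus S_\sigma)\to1,
\]
where $K^\sigma$ is the image of the group of a generic fiber. In particular, $K^\sigma$ is generated by at most $d$ elements. Let $\rho^\sigma:G^\sigma\to\Phi$ be the epimorphism induced by $x$. Base points are always taken in a generic fiber.

\begin{lema}\label{lema-kernel}
Every isomorphism $\psi:G^\tau\to G^\sigma$ sends $K^\tau$ onto $K^\sigma$.
\end{lema}

\begin{proof}
The first Betti number of $G^\sigma$ is the number of affine components of the curve. The quotients of $G^\sigma$ by $K^\sigma$ and by $\psi(K^\tau)$ are free of rank larger than half this number. So some non-zero homomorphism $G^\sigma\to\QQ$ vanishes on both subgroups. The image of $\psi(K^\tau)$ in the free group $G^\sigma/K^\sigma$ is then normal, finitely generated and of infinite index, hence trivial. The other inclusion follows by symmetry.
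\end{proof}

The free group $\Phi$ has many automorphisms. The role of (C1) is to prevent most of them from being induced by isomorphisms of our groups.

\begin{lema}\label{lema-rho}
Fix $\tau$. When $\sigma$ runs over $\Aut(\CC)$ and $\psi$ over the isomorphisms $G^\tau\to G^\sigma$, the maps $\rho^\sigma\circ\psi:G^\tau\to\Phi$ form $2^{O(d)}$ classes under conjugation in~$\Phi$.
\end{lema}

\begin{proof}
Let $G_2\subset G^\sigma$ be the subgroup of the double cover $w^2=y(y-1)(y-\lambda(x))$. This cover is an open subset of a smooth family of elliptic curves over $\CC\setminus S$, and $K^\sigma\cap G_2$ maps onto the fundamental group of a fiber. Hence the $G_2$-module $H_1(K^\sigma\cap G_2;\CC)$ has a two-dimensional irreducible quotient whose projectivization is $\rho^\sigma|_{G_2}$. Moreover $G^\sigma=K^\sigma G_2$, so this restriction determines $\rho^\sigma$.

Transport these data by $\psi$, using Lemma~\ref{lema-kernel}. The group $G^\tau$ has at most $2^d$ subgroups $G_2'$ of index $2$. For each one, $H_1(K^\tau\cap G_2';\CC)$ has dimension at most $2d$, so it has at most $d$ two-dimensional composition factors. This leaves at most $d2^d$ possibilities for $\rho^\sigma\circ\psi$ up to conjugation in $\PGL_2(\CC)$.

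Two conjugate epimorphisms onto $\Phi$ differ by an element of the normalizer of $\Phi$. This normalizer preserves the limit set $\PP^1(\mathbb R)$ and is a discrete group of isometries of the hyperbolic plane. The covolumes of such groups are bounded from below, so it contains $\Phi$ with index $O(n)=O(d)$.
\end{proof}

\subsection{Recovering the submodule}
\mbox{}

Let $\Phi'\subset\Phi$ be the subgroup of index $2$ defined by $R\to\PP^1$. We view $V$ as a subgroup of $\Hom(\Phi',\ZZ/4)$. The group $\Phi$ acts on $V$ through the hyperelliptic involution, that is, by $\pm1$.

A \emph{marking} of $G^\sigma$ is a triple $(\rho,G_1,\xi)$ consisting of an epimorphism $\rho:G^\sigma\to\Phi$, a subgroup $G_1\subset\rho^{-1}(\Phi')$ of index at most $96$ in $G^\sigma$, and a homomorphism $\xi:K_1\to\ZZ/4$, where $K_1:=K^\sigma\cap G_1$. Let $V(\rho,G_1,\xi)$ be the set of those $v\in V$ for which there is $\kappa\in K_1$ with
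\[
v(\rho(\gamma))=\xi(\gamma\kappa\gamma^{-1})-\xi(\kappa)\qquad\text{for all }\gamma\in G_1.
\]
This set is stable under $v\mapsto-v$, so it does not change if $\rho$ is conjugated in $\Phi$.

\begin{lema}\label{lema-marking}
For every $\sigma$ there is a marking $(\rho^\sigma,G_1,\xi)$ of $G^\sigma$ such that $V(\rho^\sigma,G_1,\xi)$ is a subgroup of $V$, and its intersection with $\sigma A$ has index at most $16$ in both.
\end{lema}

\begin{proof}
By (C1) and (C2), $p:X\to\PP^1\times\PP^1$ is unramified over $U^\sigma$. The cover of Proposition~\ref{prop-kill} is algebraic, and $R$, $R'$ and $p$ are defined over $\QQ$. Conjugating by $\sigma$ and comparing \'etale and singular cohomology, we obtain a connected unramified cover $Y\to p^{-1}(U^\sigma)$ of degree at most $24$ on which
\[
\sum_j\sigma\alpha_j\cup\sigma\eta_j=0.
\]
To lighten the notation, write $\alpha_j,\eta_j$ for these conjugate classes and for the homomorphisms that they induce on $G_1:=\pi_1(Y)\subset G^\sigma$.

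Since $H^2(G_1;\ZZ/4)$ injects into $H^2(Y;\ZZ/4)$, there is a function $\xi:G_1\to\ZZ/4$ with
\[
\xi(\gamma\gamma')=\xi(\gamma)+\xi(\gamma')+\sum_j\alpha_j(\gamma)\eta_j(\gamma').
\]
The $\alpha_j$ vanish on $K_1$, so $\xi|_{K_1}$ is a homomorphism. Evaluating $\xi$ on both sides of $\gamma\kappa=(\gamma\kappa\gamma^{-1})\gamma$ gives
\[
\xi(\gamma\kappa\gamma^{-1})-\xi(\kappa)=\sum_j\eta_j(\kappa)\alpha_j(\gamma),\qquad\gamma\in G_1,\ \kappa\in K_1.
\]
Hence $V(\rho^\sigma,G_1,\xi)=A'+N$, where $A':=\{\sum_j\eta_j(\kappa)\alpha_j\mid\kappa\in K_1\}\subset\sigma A$ and $N$ is the kernel of $V\to\Hom(G_1,\ZZ/4)$.

The group $K^\sigma\cap\pi_1(p^{-1}(U^\sigma))$ contains the image of the group of a punctured fiber $\{*\}\times R'$, so it surjects onto $H_1(R';\ZZ/4)$. As $K_1$ has index at most $24$ in it, $[\sigma A:A']\leq24$. Similarly, $\pi_1(p^{-1}(U^\sigma))$ surjects onto $H_1(R;\ZZ/4)$, so $|N|\leq24$. Both numbers are powers of $2$.
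\end{proof}

\begin{thm}\label{thm-lower}
There is $c_1>0$ such that, for large $d$, the groups $G^\sigma$, $\sigma\in\Aut(\CC)$, form at least $2^{c_1d^2}$ isomorphism classes.
\end{thm}

\begin{proof}
Fix $\tau$. We bound the number of submodules $\sigma A$ for which there is an isomorphism $\psi:G^\tau\to G^\sigma$. By Lemma~\ref{lema-kernel}, the marking of Lemma~\ref{lema-marking} pulls back to a marking $(\rho^\sigma\circ\psi,\psi^{-1}(G_1),\xi\circ\psi)$ of $G^\tau$, which defines the same subgroup $V_1\subset V$. Let us count the choices.
\begin{itemize}
\item[(G1)] By Lemma~\ref{lema-rho}, there are $2^{O(d)}$ first entries up to conjugation in $\Phi$.
\item[(G2)] A group with $d$ generators has $2^{O(d)}$ subgroups of index at most $96$.
\item[(G3)] The intersection of such a subgroup with $K^\tau$ is generated by at most $96d$ elements, so it has at most $4^{96d}$ homomorphisms to $\ZZ/4$.
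\item[(G4)] Once $V_1$ is known, $V_1\cap\sigma A$ is the common kernel of four characters of $V_1$, and $\sigma A$ is generated by it and four more elements. This gives at most $|V|^8=2^{32g}$ possibilities.
\end{itemize}
Thus each isomorphism class accounts for $2^{O(d)}$ elements of the orbit of $A$. By Proposition~\ref{prop-orbit} there are at least $2^{g(g+1)/2-O(d)}$ classes, and the result follows from~\eqref{eq-g}.
\end{proof}

\section{Zariski tuples and equisingular strata}\label{sec-strata}

It remains to replace $\cC$ by a curve over a number field and to bound $t(d)$. One stratification serves both purposes.

\subsection{A stratification of the space of curves}
\mbox{}

Let $F(x,y)$ be a polynomial of degree $d\geq2$ in which $y^d$ has coefficient $1$, and let $F_d$ be its form of top degree. The pairs $(F,u)$ with $u\cdot\disc F_d(1,y)=1$ form a smooth hypersurface $\cM\subset\CC^M$, where $M:=\binom{d+2}2$. It parametrizes reduced curves transversal to the line at infinity, and it contains every reduced curve of degree $d$ up to a projective transformation.

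The scheme $Z:=\{F=F_y=0\}\subset\cM\times\CC^2$ is finite and flat over $\cM$, of degree $D:=d(d-1)$. Let $\nu:\cM\to\ZZ$ count the points of its fibers. The sets $\cM_i:=\{\nu\leq i\}$ are closed and defined over $\QQ$. By a \emph{stratum} we mean a non-empty set $W\setminus\cM_{i-1}$, where $W$ is an irreducible component of $\cM_i$. The strata are irreducible and defined over $\overline\QQ$, they cover $\cM$, and $\Aut(\CC)$ permutes them.

\begin{lema}\label{lema-strata}
The homeomorphism type of $(\PP^2,\cC)$ is constant on each stratum.
\end{lema}

\begin{proof}
Along a stratum the points of $Z$ do not split, so the local intersection numbers $(F,F_y)_P$ are locally constant. By Teissier's formula,
\[
(F,F_y)_P=\mu_P(F)+(F,x-x(P))_P-1.
\]
The first two terms on the right are upper semicontinuous, so each of them is locally constant. The family is therefore $\mu$-constant at every singular point. Such a family of plane curves is equisingular, hence topologically trivial, see~\cite{LR,ACT}.
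\end{proof}

To count the strata we use the constructible functions $\varphi_j:=\binom\nu j$, $0\leq j\leq D$, extended by zero from $\cM$ to $\CC^M$. The integral of a constructible function $\varphi$ over $\Lambda$ with respect to the Euler characteristic is denoted by $\chi(\Lambda;\varphi)$. The next estimate uses auxiliary variables and Newton polytopes in the manner of Adolphson and Sperber~\cite{AS}.

\begin{lema}\label{lema-euler}
For every affine subspace $\Lambda\subset\CC^M$ and every $j\leq D$, one has $|\chi(\Lambda;\varphi_j)|\leq2^{O(d^2)}$.
\end{lema}

\begin{proof}
First, let $\Theta$ be a non-zero Laurent polynomial in $q\geq1$ variables with Newton polytope contained in a lattice polytope $\Pi$. Then
\begin{equation}\label{eq-volume}
|\chi(\{\Theta=0\}\cap(\CC^*)^q)|\leq q!\operatorname{vol}\Pi.
\end{equation}
Indeed, by~\cite{Huh} applied to the complement, the left side is the number of critical points of $\Theta^{b_0}z_1^{b_1}\cdots z_q^{b_q}$ for generic exponents. These are isolated solutions of the equations $b_i\Theta+b_0z_i\partial_i\Theta=0$, and the Bernstein--Kouchnirenko bound~\cite{Ber} applies.

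For $m\leq D$, let $Z_m$ be the $m$-th fiber power of $Z$ over $\Lambda\cap\cM$, so that $\chi(Z_m)=\chi(\Lambda\cap\cM;\nu^m)$. Let $h_1,\dots,h_e$, $e\leq M+1$, be the equation of $\cM$ and linear equations of $\Lambda$. Consider
\[
\Theta:=\sum_{l=1}^m\bigl(s_lF(x_l,y_l)+s'_lF_y(x_l,y_l)\bigr)+\sum_{i=1}^ew_ih_i-1,
\]
a polynomial in $q:=4m+e+M=O(d^2)$ variables. Forget the variables $s,s',w$. The fibers of $\{\Theta=0\}$ are empty over $Z_m$ and affine spaces elsewhere, so $\chi(\{\Theta=0\})=1-\chi(Z_m)$.

The Newton polytope of $\Theta$ lies in the lattice polytope
\[
\Pi:=\Pi_1\times\Delta_{M-d-1}\times2d\,\Delta_{d+1}.
\]
Here $\Delta_i$ is the standard simplex, and the last factor corresponds to $u$ and the coefficients of $F_d$. Naming each exponent after its variable, $\Pi_1$ is the subset of the positive orthant given by
\[
\sum(s_l+s_l')+\sum w_i\leq1,\qquad x_l+y_l\leq d(s_l+s_l').
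\]
Dirichlet's integral gives $\operatorname{vol}\Pi_1=(3d^2)^m/(4m+e)!$. Hence $q!\operatorname{vol}\Pi\leq3^q(3d^2)^m(2d)^{d+1}$. The normalized volume of a face of a lattice polytope is at most that of the polytope. Applying~\eqref{eq-volume} on the coordinate tori of $\CC^q$, of which there are $2^q$, we get
\[
|\chi(Z_m)|\leq2^{O(d^2)}d^{2m}.
\]
Finally, the coefficients of the polynomial $\binom\nu j$ are, up to sign, those of $\binom{\nu+j-1}j$. Therefore $|\chi(\Lambda;\varphi_j)|\leq2^{O(d^2)}\binom{d^2+j-1}{j}\leq2^{O(d^2)}$.
\end{proof}

\begin{prop}\label{prop-upper}
There are $2^{O(d^2)}$ strata.
\end{prop}

\begin{proof}
The local Euler obstructions $\Eu_W$ of the irreducible closed subvarieties $W\subset\CC^M$ form a basis of the constructible functions. Write
\[
(-1)^{\dim\cM}\varphi_j=\sum_Wn_{j,W}(-1)^{\dim W}\Eu_W.
\]
The $j$-th fiber power of $Z$ over $\cM$ is a local complete intersection, finite over $\cM$ and of the same dimension. So the direct image of its constant sheaf $\QQ$, shifted by $\dim\cM$, is perverse. The summand on which the symmetric group acts by the sign has stalks of dimension $\varphi_j$. Characteristic cycles of perverse sheaves are effective, so $n_{j,W}\geq0$; see~\cite[Chapters~4 and~5]{Dim} for these facts.

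The characteristic function of $\cM_i$ is a linear combination of the $\varphi_j$. Its expansion contains $\Eu_W$ for each irreducible component $W$ of $\cM_i$. Hence every such $W$ has $n_{j,W}>0$ for some $j$, and it is enough to bound $\sum n_{j,W}$.

Take a generic flag of affine subspaces $\Lambda_l\subset\CC^M$ of codimension $l$, with $\Lambda_{M+1}=\emptyset$. By~\cite{STV}, the number
\[
(-1)^{\dim W-l}\bigl(\chi(\Lambda_l;\Eu_W)-\chi(\Lambda_{l+1};\Eu_W)\bigr)
\]
counts the critical points of a generic linear function on $W_{\rm reg}\cap\Lambda_l$. It is non-negative, and it equals $\deg W\geq1$ for $l=\dim W$. Thus
\[
\sum_Wn_{j,W}\leq2\sum_{l=0}^M|\chi(\Lambda_l;\varphi_j)|,
\]
and Lemma~\ref{lema-euler} concludes the proof.
\end{proof}

\begin{thm}\label{thm-main}
There are constants $c_1,c_2>0$ such that, for every large $d$:
\begin{enumerate}
\item Some reduced curve of degree $d$ defined over a number field has at least $2^{c_1d^2}$ Galois conjugates with pairwise non-isomorphic groups.
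\item The pairs $(\PP^2,\cC)$, with $\cC$ reduced of degree $d$, have at most $2^{c_2d^2}$ homeomorphism types.
\end{enumerate}
In particular, the number of groups of curves of degree $d$ is $2^{\Theta(d^2)}$. So are the maximal number of them with the same profinite completion and the maximal size of an arithmetic Zariski tuple of degree $d$.
\end{thm}

\begin{proof}
Part~(2) follows from Lemma~\ref{lema-strata} and Proposition~\ref{prop-upper}. For~(1), move the curve $\cC$ of \S\ref{subsec-curves} into $\cM$ by a projective transformation, and choose a $\overline\QQ$-point $\cC'$ in a stratum containing it. For every $\sigma\in\Aut(\CC)$, the curves $\cC^\sigma$ and $(\cC')^\sigma$ lie in the conjugate stratum. They have isomorphic groups by Lemma~\ref{lema-strata}, so Theorem~\ref{thm-lower} applies to $\cC'$. The last assertions hold because conjugate curves have the same combinatorics and isomorphic \'etale fundamental groups.
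\end{proof}

\subsection{Final comments}
\mbox{}

The constant $c_1$ given by this proof is very small, and no attempt has been made to improve it. The curves of Theorem~\ref{thm-main}(1) are reducible, and the singularities coming from $B$ are not controlled. The vertical lines are essential for Lemma~\ref{lema-kernel}, so the method does not decide whether one Galois orbit of irreducible curves can carry $2^{cd^2}$ groups.

\begin{thebibliography}{99}

\bibitem{AS} A.~Adolphson and S.~Sperber, \emph{On the degree of the $L$-function associated with an exponential sum}, Compositio Math. \textbf{68} (1988).

\bibitem{ACC} E.~Artal, J.~Carmona, and J.I.~Cogolludo, \emph{Effective invariants of braid monodromy}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{ACGM} E.~Artal, J.I.~Cogolludo, B.~Guerville-Ball\'e, and M.~Marco, \emph{An arithmetic Zariski pair of line arrangements with non-isomorphic fundamental group}, RACSAM \textbf{111} (2017).

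\bibitem{ACT} E.~Artal, J.I.~Cogolludo, and H.~Tokunaga, \emph{A survey on Zariski pairs}, Adv. Stud. Pure Math. \textbf{50} (2008).

\bibitem{AT} E.~Artal and H.~Tokunaga, \emph{Zariski $k$-plets of rational curve arrangements and dihedral covers}, Topology Appl. \textbf{142} (2004).

\bibitem{BCG} I.~Bauer, F.~Catanese, and F.~Grunewald, \emph{Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. \textbf{199} (2015).

\bibitem{Bel} G.V.~Belyi, \emph{Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

\bibitem{Ber} D.N.~Bernstein, \emph{The number of roots of a system of equations}, Funct. Anal. Appl. \textbf{9} (1975).

\bibitem{Deg} A.~Degtyarev, \emph{Zariski $k$-plets via dessins d'enfants}, Comment. Math. Helv. \textbf{84} (2009).

\bibitem{Dim} A.~Dimca, \emph{Sheaves in topology}, Universitext, Springer, 2004.

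\bibitem{GJ} G.~Gonz\'alez-Diez and A.~Jaikin-Zapirain, \emph{The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces}, Proc. Lond. Math. Soc. \textbf{111} (2015).

\bibitem{Huh} J.~Huh, \emph{The maximum likelihood degree of a very affine variety}, Compos. Math. \textbf{149} (2013).

\bibitem{dJ} A.J.~de~Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004).

\bibitem{LR} L\^e D.T. and C.P.~Ramanujam, \emph{The invariance of Milnor's number implies the invariance of the topological type}, Amer. J. Math. \textbf{98} (1976).

\bibitem{LP} M.~L\"onne and M.~Penegini, \emph{On Zariski multiplets of branch curves from surfaces isogenous to a product}, Michigan Math. J. \textbf{69} (2020).

\bibitem{Nor} M.V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

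\bibitem{Sch} E.F.~Schaefer, \emph{$2$-descent on the Jacobians of hyperelliptic curves}, J. Number Theory \textbf{51} (1995).

\bibitem{STV} J.~Seade, M.~Tib\u{a}r, and A.~Verjovsky, \emph{Global Euler obstruction and polar invariants}, Math. Ann. \textbf{333} (2005).

\bibitem{Ser} J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris \textbf{258} (1964).

\bibitem{Shi} I.~Shimada, \emph{On arithmetic Zariski pairs in degree $6$}, Adv. Geom. \textbf{8} (2008).

\bibitem{Zar} O.~Zariski, \emph{On the problem of existence of algebraic functions of two variables possessing a given branch curve}, Amer. J. Math. \textbf{51} (1929).

\end{thebibliography}

\end{document}
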